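# Global linear convergence of additive Schwarz methods for the $p$-Laplacian with arbitrary data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Additive Schwarz methods for the $p$-Laplacian are known to converge sublinearly in general. If the gradient of the discrete solution vanishes nowhere, they converge linearly in the limit, at a rate that depends on that solution. We remove these restrictions by adapting the space decomposition to the iterate. For every $p\in(1,\infty)$ and every shape-regular mesh with $N$ elements, we construct one-dimensional subspaces whose overlap and quasi-norm stability constant are polylogarithmic in $N$. The resulting method converges linearly from the first step, with rate $1-1/\operatorname{polylog}N$, independently of the load, the initial guess, the coefficient and the mesh grading. An iteration, including the construction of the subspaces, takes nearly linear work and polylogarithmic parallel time. The main ingredient is a stable decomposition theorem for arbitrary networks of convex edge energies with two-sided power growth.

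## 1. Introduction

Let $\Omega\subset\mathbb R^d$ be a bounded polyhedral domain, $1<p<\infty$, and $\rho$ a positive coefficient. We study the problem

$$-\nabla\cdot(\rho|\nabla u|^{p-2}\nabla u)=f\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,$$

whose solution minimizes the energy

$$F(v)=\frac1p\int_\Omega\rho|\nabla v|^p\,dx-\langle f,v\rangle .$$

An additive Schwarz method minimizes $F$ over many small subspaces in parallel and adds the damped corrections. For the usual two-level decomposition, Tai and Xu [27] and Park [22] proved sublinear rates. Lee and Park [14] obtained asymptotic linear convergence by working with the quasi-norm [3]

$$\|w\|_{(\nabla v)}^2=\int_\Omega\rho\,(|\nabla v|+|\nabla w|)^{p-2}|\nabla w|^2\,dx,$$

which is equivalent to the Bregman distance $D_F(v+w,v)=F(v+w)-F(v)-\langle F'(v),w\rangle$. Their theorem assumes that the gradient of the discrete solution $u^*$ vanishes nowhere. Their bound on the rate involves $\max|\nabla u^*|/\min|\nabla u^*|$, which is not controlled under mesh refinement near a critical point. They also show that the Poincaré–Friedrichs inequality behind their proof can fail when the gradient vanishes.

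This leaves the basic question open: can a parallel subspace correction method solve the $p$-Laplacian for all data about as fast as it solves the Laplacian? We show that it can, up to logarithmic factors. We prove a quasi-norm stable decomposition for every $v$ (Theorem 2.1) and deduce global linear convergence (Theorem 2.2). Relative accuracy $\varepsilon$ then costs $N\operatorname{polylog}(N)\log(1/\varepsilon)$ operations and parallel time $\operatorname{polylog}(N)\log(1/\varepsilon)$ (Corollary 2.3). The same results hold on arbitrary weighted graphs.

For linear problems with rough coefficients, robustness is obtained from spectral coarse spaces [7]. The quasi-norm poses a further difficulty, because it is not homogeneous. The cheapest shape of a cutoff function depends on its height, so the eigenfunctions of a single linearization do not describe it. We build separate functions for each dyadic height, and split $w$ by a nonlinear procedure.

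Among other solvers, the relaxed Kačanov iteration of [5] has an algebraic rate. Loisel's barrier method [20] takes about $\sqrt N$ Newton steps. His multigrid version [21] takes polylogarithmically many under regularity hypotheses that include a uniform discrete reverse Hölder inequality. On graphs, the quasi-norm estimate is known as iterative refinement [1], and one-dimensional corrections along cuts are studied in [11]. Sequential time $N^{1+o(1)}$ is achieved in [4]. The closest parallel result we know gives work $N^{1+o(1)}$ and depth $N^{o(1)}$ for approximate minimum-cost flow [9]. Nearly linear work with polylogarithmic depth is known for $p=2$ [24] and for approximate maximum flow [2]. The nearly linear scaling reported in [19] rests on an observed iteration count. Oblivious routing for homogeneous $\ell_p$ norms is treated in [6].

Our proof borrows several ideas from graph algorithms. We use congestion approximators [25, 2] as a black box. We adapt the cut-matching game [13] with an entropy potential [12], fair cuts [15], and isolating cuts [16]. Our hierarchy is modeled on boundary-linked, length-constrained and non-nested expander hierarchies [8, 10, 17]. Using a solver to rebuild its own preconditioner follows [23], and the continuation in a regularization parameter is in the spirit of [18].

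Section 2 states the method and the results. Section 3 reduces them to a proposition about networks, which is proved in Sections 4 and 5. Section 6 concludes.

## 2. Additive Schwarz methods

Constants $C$, and those hidden in $\lesssim$ and $\approx$, depend only on $p$, $d$ and the shape regularity. For networks they depend on the growth exponent $q$ defined below. The letter $K$ denotes a quantity of the form $C\log^C N$ and may change between occurrences. Since $N$ serves only as an upper bound on the size, we assume that it exceeds a suitable constant.

We count operations in exact real arithmetic, with unit cost for elementary functions and random samples. An object is computed *efficiently* if a randomized parallel algorithm finds it with work $NK$ and depth $K$, with failure probability below any prescribed power of $1/N$.

### 2.1. Discretization and space decomposition

Let $\mathcal T$ be a conforming shape-regular mesh of at most $N$ simplices. Quasi-uniformity is not required. Let $\rho$ be constant on each element, and let $V$ be the space of continuous piecewise linear functions vanishing on $\partial\Omega$. The load $f\in V^*$ is arbitrary, and $u^*$ minimizes $F$ over $V$.

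**Theorem 2.1.** *There is $K_0=C\log^CN$ such that, for every $v\in V$ and $Z>0$, there are subspaces $V_k=\mathbb R\chi_k\subset V$ with the following properties.*

1. *On each element, at most $K_0$ of the $\chi_k$ are nonzero.*
2. *Every $w\in V$ with $\|w\|^2_{(\nabla v)}\le Z$ can be written as $w=\sum_kw_k$, with $w_k\in V_k$ and*
$$\sum_k\|w_k\|^2_{(\nabla v)}\le K_0Z .$$

*The functions $\chi_k$ can be computed efficiently.*

### 2.2. The additive Schwarz method

The following algorithm is that of [27, 22, 14], except that the subspaces change with the iterate.

**Algorithm 1.** Choose $u^{(0)}\in V$ and $Z_0\ge F(u^{(0)})-F(u^*)$ with $Z_0>0$. Put $\tau=1/K_0$. For $n=0,1,\dots$, take subspaces $V_k$ as in Theorem 2.1 for $v=u^{(n)}$ and $Z=Z_n$, and set

$$w_k^{(n+1)}=\operatorname*{argmin}_{w_k\in V_k}F(u^{(n)}+w_k),\qquad u^{(n+1)}=u^{(n)}+\tau\sum_kw_k^{(n+1)},\qquad Z_{n+1}=(1-\gamma^{-1})Z_n .$$

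**Theorem 2.2.** *There is $\gamma=C\log^CN$ such that, for all $f$, $\rho$ and $u^{(0)}$, Algorithm 1 satisfies*

$$F(u^{(n)})-F(u^*)\le(1-\gamma^{-1})^nZ_0\qquad\text{for all }n\ge0 .$$

**Corollary 2.3.** *For $\varepsilon\in(0,1/2)$, one can compute $u\in V$ with $F(u)-F(u^*)\le\varepsilon|F(u^*)|$ using work $NK\log(1/\varepsilon)$ and depth $K\log(1/\varepsilon)$, with failure probability at most $N^{-10}\log(1/\varepsilon)$. The same holds for the energy $\frac1p\sum_{e=ij}\rho_e|x_i-x_j|^p-f\cdot x$ on any connected weighted graph with $N$ edges and one node held at zero.*

**Remark 2.4.** There is also a two-level version. Partition the mesh into subdomains, with interface nodes $\Gamma$. Let the coarse space be spanned by those $\chi_k$ that do not vanish on $\Gamma$. Its dimension is at most $K_0\,\#\Gamma$. Every other $\chi_k$ is the sum of its restrictions to the subdomains. By the overlap bound, grouping the $w_k$ accordingly costs a factor $K$. Thus the proof of Theorem 2.2 applies to the two-level algorithm of [14] with this coarse space.

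## 3. Convergence analysis

### 3.1. The quasi-norm as a network energy

Put $\underline p=\min\{p,2\}$. For $v,w\in V$ and $t\ge0$, [14, Lemmas 3.1–3.3] give

$$D_F(v+w,v)\approx\|w\|^2_{(\nabla v)}\approx\|w\|^2_{(\nabla(v+w))},\qquad \|tw\|^2_{(\nabla v)}\le\max\{t^2,t^p\}\|w\|^2_{(\nabla v)}.\tag{3.1}$$

These come from pointwise inequalities for two vectors, so they hold for every $d$ and $\rho$.

Fix $q\ge1$. A *law* is an odd function $g$, positive on $(0,\infty)$, such that

$$(t/s)^{1/q}\le g(t)/g(s)\le(t/s)^q\qquad(0<s\le t).$$

Its *energy* $\varphi(t)=\int_0^tg$ is even and convex. For $0<\delta\le1$,

$$\begin{gathered}\varphi(t)\approx tg(t),\qquad \delta^{1+q}\varphi(t)\le\varphi(\delta t)\le\delta^{1+1/q}\varphi(t),\qquad |g(s)t|\le\delta\varphi(s)+C_\delta\varphi(t),\\ |g(t+\delta s)-g(t)|\lesssim\delta^{1/q}g(|t|+|s|).\end{gathered}\tag{3.2}$$

For the last estimate, bound the left side by $Cg(\delta|s|)$ if $|t|\le2\delta|s|$, and by $C(\delta|s|/|t|)^{1/q}g(|t|)$ otherwise.

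A *network* is a connected multigraph with at most $N$ nodes and at most $N$ edges, with a law $g_e$ on each edge $e=ij$. We write

$$\nabla_ex=x_i-x_j,\qquad \Phi(x)=\sum_e\varphi_e(\nabla_ex).$$

We assume that $g_e$, $\varphi_e$ and $\varphi_e^{-1}$ can be evaluated at unit cost. The *overlap* of a family $\{\chi_k\}$ of node functions is the largest number of members that are nonzero at one node. A *splitting* of $x$ is a representation $x=\sum_kx^{(k)}$ with $x^{(k)}\in\mathbb R\chi_k$.

Given $v\in V$, merge all boundary vertices of the mesh into one node $o$. For each element $T$, of diameter $h_T$, join each pair of its vertices by an edge with law

$$g_e(t)=\rho_T|T|h_T^{-p}\max\{h_T|\nabla v|_T,|t|\}^{p-2}t,$$

and discard loops. This is a law with $q=\max\{p-1,1/(p-1)\}$. Shape regularity gives $h_T|\nabla w|_T\approx\max_{i,j\in T}|w_i-w_j|$, and hence

$$\Phi(w)\approx\|w\|^2_{(\nabla v)}.\tag{3.3}$$

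### 3.2. Quasi-norm stable decomposition

By (3.3), Theorem 2.1 is a special case of the following result.

**Theorem 3.1.** *Given a network, a node $o$ and $Z>0$, one can efficiently compute a family of functions vanishing at $o$, with overlap at most $K$, such that every $x$ with $x_o=0$ and $\Phi(x)\le Z$ has a splitting with $\sum_k\Phi(x^{(k)})\le KZ$.*

We reduce this to laws of polynomially bounded size. A law has *range $P$* if $g(t)/t$ lies in $[1/P,P]$ and is constant on each of $(0,1/P]$ and $[P,\infty)$. We always take $N\le P\le N^C$. A *frame* for an energy $\Psi$ is a family with overlap at most $K$ such that every $x$ has a splitting with

$$\sum_k\Psi(x^{(k)})\le K\Psi(x),\qquad \|x^{(k)}\|_\infty\le K\|x\|_\infty .$$

**Proposition 3.2.** *If all laws of a network have range $P$, then a frame for $\Phi$ on the space $\{x:x_o=0\}$ can be computed efficiently.*

The proof is given in Section 5.3.

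*Proof of Theorem 3.1.* Normalize $Z=1$. Put $\ell_e=\varphi_e^{-1}(1)$ and $M=N^4$. Convexity gives $\varphi_e(t)\le|t|/\ell_e$ for $|t|\le\ell_e$.

*Construction.* For $\nu\in\mathbb Z$, a *$\nu$-cell* is a component of the spanning subgraph formed by the edges with $\ell_e\le M^\nu$. In each $(\nu+2)$-cell $U$, choose a $\nu$-cell with the most nodes as its *root*. If $U$ contains several $\nu$-cells, form a network $G_{\nu,U}$ whose nodes are these cells. Its edges are the edges between different cells with $\ell_e\le M^{\nu+2}$. Each original edge occurs in at most two such networks.

Give each such edge the energy $\varphi_e(M^\nu t)$. Then replace its law on $[0,1/M]$ and on $[M^2,\infty)$ by multiples of $t$, keeping it continuous. For $|t|\le M^2$ this changes the energy by $O(1/M)$. The new laws have range $N^C$.

Glue all the $G_{\nu,U}$ together at their roots and apply Proposition 3.2, with the common root as the distinguished node. Restrict each resulting function to each $G_{\nu,U}$, and view the restriction as a function on the original nodes that vanishes outside $U$.

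Such a function is nonzero at a node only if that node's $\nu$-cell is not a root. Its $(\nu+2)$-cell is then at least twice as large as its $\nu$-cell. This happens for at most $2\log_2N$ values of $\nu$, so the overlap is at most $K$. The tree of cells is computed efficiently by divide and conquer on the sorted edges, with one parallel connectivity computation per recursion level.

*Splitting.* Let $x_o=0$ and $\Phi(x)\le1$, so that $|\nabla_ex|\le\ell_e$. Let $B_\nu\subset\mathbb R$ be the union of the intervals between $x_i$ and $x_j$ over all edges $e=ij$ with $\ell_e\le M^\nu$. Define

$$x^\nu_i=\int_0^{x_i}\mathbf 1_{B_{\nu+1}\setminus B_\nu}(t)\,dt .$$

Then $x=\sum_\nu x^\nu$ by connectivity, $x^\nu$ is constant on $\nu$-cells, and $\|x^\nu\|_\infty\le NM^{\nu+1}$. Since $\sum_\nu|\nabla_ex^\nu|=|\nabla_ex|$, convexity gives $\sum_\nu\Phi(x^\nu)\le1$.

Starting from $z^\nu=0$ for very negative $\nu$, define $z^\nu$ on each $(\nu+2)$-cell to be the value of $x^\nu+z^{\nu-2}$ at its root. Then $\|z^\nu\|_\infty\le2NM^{\nu+1}$. The functions

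$$y^\nu=x^\nu+z^{\nu-2}-z^\nu$$

are constant on $\nu$-cells, vanish on roots, and sum to $x$ up to an additive constant.

On an edge of $G_{\nu,U}$, the function $z^\nu$ is constant and $z^{\nu-2}$ has energy at most $4N/M$. So the functions $M^{-\nu}y^\nu$ together define a function on the glued network with energy $O(1)$ and supremum at most $4NM$. Split it by the frame. All pieces have supremum at most $KNM\le M^2/2$.

Restrict the pieces and scale them back. For a piece belonging to $G_{\nu,U}$, restoring the original law adds $O(1/M)$ to the energy of each edge of $G_{\nu,U}$. An edge with $\ell_e>M^{\nu+2}$ contributes at most $KN/M$, and all other edges contribute zero. There are at most $KN$ pieces, so their total energy is at most $K+KN^3/M$.

Finally, replace every $\chi_k$ by $\chi_k-\chi_k(o)$. This removes the additive constant, preserves energies, and at most doubles the overlap. ∎

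### 3.3. Proofs of Theorem 2.2 and Corollary 2.3

*Proof of Theorem 2.2.* Write $v=u^{(n)}$, $Z=Z_n$ and $\zeta=F(v)-F(u^*)$. Assume inductively that $\zeta\le Z$. By (3.1), $w=u^*-v$ satisfies $\|w\|^2_{(\nabla v)}\approx D_F(v,u^*)=\zeta$.

Applying Theorem 2.1 to a constant multiple of $w$ gives $w=\sum_kw_k$ with $\sum_k\|w_k\|^2_{(\nabla v)}\lesssim K_0Z$. Convexity gives $\langle F'(v),w\rangle\le-\zeta$. Hence, for some $C_1\ge1$ and $t=(4C_1K_0)^{-1/(\underline p-1)}$,

$$\sum_k\big[F(v+tw_k)-F(v)\big]\le-t\zeta+C_1t^{\underline p}K_0Z=-t\zeta+tZ/4.\tag{3.4}$$

At most $1/\tau$ corrections are nonzero on any element. Elementwise convexity therefore yields

$$F(u^{(n+1)})-F(v)\le\tau\sum_k\big[F(v+w_k^{(n+1)})-F(v)\big].$$

We need only the following consequence of exact local minimization:

$$\sum_k\big[F(v+w_k^{(n+1)})-F(v)\big]\le\frac12\sum_k\big[F(v+tw_k)-F(v)\big]+\frac{tZ}8.\tag{3.5}$$

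These three inequalities give

$$F(u^{(n+1)})-F(u^*)\le(1-\tau t/2)\zeta+\tau tZ/4\le(1-\tau t/4)Z .$$

The theorem follows with $\gamma=4K_0/t$. ∎

*Proof of Corollary 2.3.* We first obtain (3.5) by a finite search. Let $\alpha_k=\min_e\varphi_e^{-1}(Z)/|\nabla_e\chi_k|$, so that $Z\le\Phi(\alpha_k\chi_k)\lesssim NZ$. Since $F(v\pm\alpha_k\chi_k)\ge F(v)-Z$, we have $|\langle F'(v),\alpha_k\chi_k\rangle|\lesssim NZ$.

Choose the best coefficient of $\chi_k$ among $0$ and $\pm2^j\alpha_k$ with $|j|\le C\log N$. The coefficient of $tw_k$ has absolute value at most $K\alpha_k$. If it lies within the tested range, convexity shows that some tested value achieves half its decrease. The coefficients below that range contribute a total decrease of at most $tZ/8$, for $C$ large enough. Thus (3.5) holds. By the overlap bound, all these tests together are efficient.

Take $u^{(0)}=0$. The network for $v=0$ has energies proportional to $|t|^p$. Its energy is within a factor $N^C$ of the energy of a maximum-weight spanning tree. On a tree, the minimum of the energy minus the load is given explicitly by subtree sums of the load. This gives, efficiently, a number $Z_0$ with $|F(u^*)|\le Z_0\le N^C|F(u^*)|$. So $O(\gamma\log(N/\varepsilon))$ iterations suffice.

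For graphs, use the same argument with edges as elements. ∎

## 4. Frames and quasi-solutions

Fix a network $G$ whose laws have range $P$, and put $Q=P^6$. A *grounded edge* at a node $i$ is an edge with $\nabla_ex=x_i$. An *extension* of $G$ adds between $1$ and $3N$ grounded edges with laws of range $Q$. By summing along a path to the ground, its energy $\Psi$ satisfies

$$Q^{-3}\|x\|_\infty^2\le\Psi(x)\le Q^3\|x\|_\infty^2.\tag{4.1}$$

The proof of Proposition 3.2 runs in a cycle. Certain cutoff functions, called profiles, yield frames (Lemma 4.3). Frames yield a nonlinear solver (Lemma 4.4). The solver yields new profiles, whose quality does not depend on that of the old ones (Lemma 5.3). We can therefore deform an easy network into $G$ without accumulating losses.

### 4.1. From profiles to frames

A *profile* is a node function with values in $[0,1]$. It *cuts* the edge $ij$ at $\theta\in(0,1)$ if exactly one of its values at $i$ and $j$ exceeds $\theta$. Given profiles $X_1,\dots,X_J$ and an *amplitude* $a>0$, define

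$$c_e(\theta)=\min\Big(\{g_e(a)\}\cup\{g_e(a|\nabla_eX_l|):X_l\text{ cuts }e\text{ at }\theta\}\Big).$$

A *step function* assigns to each node $i$ a function $y_i(\theta)$ that depends only on which of the inequalities $X_l(i)>\theta$ hold.

**Definition 4.1.** The profiles are *$\lambda$-good at amplitude $a$* if $J\le\lambda$ and every $x$ admits a step function $y$ with

$$|y_i(\theta)-x_i|\le\lambda a,\qquad a\sum_e\int_0^1c_e(\theta)\,\mathbf 1[\nabla_ey(\theta)\ne0]\,d\theta\le\lambda\Phi(x).\tag{4.2}$$

We use the following published result. Here $\operatorname{cap}(S)$ is the total capacity of the edges leaving $S$.

**Theorem 4.2** (Agarwal et al. [2]). *Consider a connected undirected graph with polynomially bounded ratio of capacities. With high probability, in nearly linear work and polylogarithmic depth, one can compute a rooted tree of polylogarithmic height whose leaves are the nodes, with the following property. Any demand $b$ with total zero that satisfies $|b(S)|\le\operatorname{cap}(S)$ for the leaf set $S$ of every subtree can be routed in the graph with polylogarithmic congestion.*

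By linear programming duality, every node function $y$ is then a constant plus $\sum_S\alpha_S\mathbf 1_S$, where

$$\sum_S|\alpha_S|\operatorname{cap}(S)\le K\sum_e\operatorname{cap}(e)|\nabla_ey|,\qquad|\alpha_S|\le2\|y\|_\infty.\tag{4.3}$$

To obtain the second bound, truncate the partial sums along the paths from the root to $[\min y,\max y]$. This increases no $|\alpha_S|$.

Let $\mathcal A$ be the set of powers of two in $[Q^{-8},Q^8]$.

**Lemma 4.3.** *Given $\lambda$-good profiles for $G$ at every $a\in\mathcal A$, with $\lambda\le K$, one can efficiently compute a frame for any extension of $G$.*

*Proof. Construction.* For $a,2a\in\mathcal A$, pool the profiles of these two amplitudes. Define $c_e$ from the pooled list at amplitude $a$, and put $c_e=g_e(a)$ on grounded edges. The profile values at a node $i$ divide $(0,1)$ into at most $K$ intervals $I$.

Form a graph with nodes $(i,I)$ and one further node $*$, and with the following edges.

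- An edge $e=ij$ gives edges from $(i,I)$ to $(j,I')$ of capacity $\int_{I\cap I'}c_e$.
- A grounded edge $e$ at $i$ gives edges from $(i,I)$ to $*$ of capacity $|I|g_e(a)$.
- Every $(i,I)$ is also joined to $*$ by an edge of capacity zero.

Raise all capacities by $aQ^{-4}$ and apply Theorem 4.2. Replace each set $S$ containing $*$ by its complement, and define

$$\chi_S(i)=\sum_{I:\,(i,I)\in S}|I| .$$

Our family consists of these functions, for all $a$, together with the indicators of single nodes. Its overlap is at most $K$.

*Energy of one function.* We claim that

$$\Psi(\alpha\chi_S)\le K|\alpha|\operatorname{cap}(S)\qquad\text{if }|\alpha|\le Ka.\tag{4.4}$$

Fix $e$, and consider the set of $\theta$ at which $\mathbf 1_S$ differs at the two ends of $e$. Partition it according to the term that attains the minimum in $c_e(\theta)$. The parts have measures $t_l\le h_l$, where $h_0=1$ and $h_l=|\nabla_eX_l|$ for $l\geq1$. Since $|\nabla_e\chi_S|\le\sum_lt_l$,

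$$\varphi_e(\alpha\nabla_e\chi_S)\le\max_l\varphi_e(K|\alpha|t_l)\le K|\alpha|\sum_lt_l\,g_e(ah_l).$$

Summing over $e$ proves (4.4).

*Splitting.* Suppose first that $Q^{-3}\le\|x\|_\infty\le Q^5$. For each $a$, take a step function $y^a$ as in (4.2), and replace its values of modulus at most $(\lambda+1)a$ by zero. This creates no new jumps on edges of $G$, and $|y^a-x|\le(2\lambda+1)a$.

Now $y_i^a(\theta)\ne0$ implies $|x_i|>a$. So the second inequality of (4.2) extends to the grounded edges, with right side $K\Psi(x)$. Also, $y^a=0$ for $a\ge\|x\|_\infty$.

For $a<\|x\|_\infty$, the difference $y^a-y^{2a}$ is a function on the graph constructed above. It vanishes at $*$ and is bounded by $Ka$. The pooled capacities are no larger than those of either list. Raising the capacities costs at most $KNa^2Q^{-4}\le K\Psi(x)$, by (4.1). So for this function the first bound in (4.3) is at most $K\Psi(x)$.

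Integrate its expansion over $\theta$ and apply (4.4). This splits $\int_0^1(y^a-y^{2a})\,d\theta$ into pieces of size at most $Ka$ and total energy at most $K\Psi(x)$. Summing over the $O(\log N)$ amplitudes gives $x$, up to a remainder bounded by $KQ^{-8}$. Split the remainder into node indicators. By (4.1), this costs at most $KQ^{-12}\le K\Psi(x)$.

If $0<\|x\|_\infty<Q^{-3}$, scale $x$ to have norm $Q^{-3}$, split it, and scale back. All energies involved are quadratic.

If $\|x\|_\infty>Q^5$, write $x=tx'$ with $\|x'\|_\infty=Q^5$, and multiply a splitting of $x'$ by $t$. The energy $\Psi$ differs from a quadratic form by at most $Q^4$, so $|t^{-2}\Psi(ty)-\Psi(y)|\le2Q^4$ for all $y$. There are at most $Q^2$ pieces and $\Psi(x')\ge Q^7$, so the frame bounds persist. ∎

### 4.2. From frames to quasi-solutions

A small energy error will not suffice in Section 5. We need an exactly conserved flow that obeys the law of every edge up to a factor of two.

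Let $\Phi'$ be the energy of a graph with at most $3N$ edges, possibly grounded, whose laws satisfy $g_e(t)/t\in[1/Q,Q]$. Let $m_i\in[1/Q,Q]$ be node masses with total $|m|$, and let $b_i\in\{0,1\}$ be targets. A *quasi-solution* consists of $Y$, $\sigma$ and $s$ such that

$$\sum_e\sigma_e\nabla_ey=\sum_is_iy_i\ \text{ for all }y,\qquad \sigma_e=\beta_eg_e(\nabla_eY),\qquad s_i=\beta_im_i(b_i'-Y_i),\tag{4.5}$$

for some $\beta_e,\beta_i\in[\frac12,2]$ and some $b'$ with $\|b'-b\|_\infty\le1/N$.

**Lemma 4.4.** *Given a frame for $\Psi(y)=\Phi'(y)+\frac12\sum_im_iy_i^2$, a quasi-solution can be computed efficiently.*

*Proof.* Treat the masses as grounded edges with laws $m_it$. Put $z_e=Y_i-b_i$ on these edges and $z_e=\nabla_eY$ on all others. Let $S=\lceil C\log N\rceil$ and $\beta=2^{1/S}$.

We run $S$ stages. After $j$ stages, each $\sigma_e$ will lie between $\beta^{-j}g_e(z_e)$ and $\beta^jg_e(z_e)$. Start with $Y=0$ and $\sigma_e=g_e(z_e)$. Define the residual and its size by

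$$r(y)=-\sum_e\sigma_e\nabla_ey,\qquad\Psi^*(r)=\sup_y\big[r(y)-\Psi(y)\big].$$

It suffices to halve $\Psi^*(r)$ in each stage. Indeed, (4.1) holds for $\Psi$, so the final residual at node $i$ is then at most $m_i/(2N)$. It can be absorbed by changing $b_i$ by at most $1/N$.

*One Schwarz step.* For any functional $r$, choose $\alpha_k$ attaining at least half the maximum of $\alpha r(\chi_k)-\Psi(\alpha\chi_k)$. The maximizer is within a factor $Q$ of $r(\chi_k)/\sum_e|\nabla_e\chi_k|^2$, so $O(\log N)$ dyadic trials suffice. With $\Delta$ the overlap, put

$$u_r=\frac1{2\Delta}\sum_k\alpha_k\chi_k,\qquad\Gamma(r)=r(u_r)-\Psi(u_r).$$

Let $y$ attain $\Psi^*(r)$, and split it by the frame. For $t$ equal to a small enough inverse power of $K$,

$$\sum_k\big[r(ty^{(k)})-\Psi(ty^{(k)})\big]\ge t\,r(y)-Kt^{1+1/q}\Psi(y)\ge t\Psi^*(r).$$

Edgewise convexity now gives a polylogarithmic $K_1$ with

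$$\Psi^*(r)/K_1\le\Gamma(r)\le\Psi^*(r).\tag{4.6}$$

*Modified laws.* In stage $j+1$, define

$$\tilde g_e(t)=\operatorname{median}\big\{\sigma_e+g_e(t),\ \beta^{-j-1}g_e(z_e+t),\ \beta^{j+1}g_e(z_e+t)\big\}-\sigma_e .$$

For any $y$, the update $Y\leftarrow Y+y$, $\sigma_e\leftarrow\sigma_e+\tilde g_e(\nabla_ey)$ gives the required bounds on $\sigma_e$. The function $\tilde g_e$ is increasing. We claim that, for $0<\delta\le1$,

$$K^{-1}\le\tilde g_e(t)/g_e(t)\le K\quad(t\neq0),\qquad|\tilde g_e(t+\delta t')-\tilde g_e(t)|\le K\delta^{1/q}g_e(|t|+|t'|).\tag{4.7}$$

Let $\xi=(CS)^{-q}$ with $C$ large. For $|t|\le\xi|z_e|$, the median is the first entry, so $\tilde g_e=g_e$. For larger $|t|$, we have $|\tilde g_e(t)|\le4g_e(|z_e|+|t|)\le Kg_e(|t|)$.

The lower bound follows from monotonicity when $\xi|z_e|\le|t|\le C|z_e|$. For $|t|\ge C|z_e|$, it follows from $|\tilde g_e(t)|\ge\frac12|g_e(z_e+t)|-2|g_e(z_e)|$.

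The second estimate in (4.7) is (3.2) if $|t|+|t'|\le\xi|z_e|$. Otherwise, apply (3.2) to each of the three entries of the median.

*One stage.* Let $Z=\Psi^*(r)>0$ and

$$\mathcal J(y)=\sum_e\int_0^{\nabla_ey}\tilde g_e-r(y).$$

For $0<t\le1$ we have $r(y)\le Z/t+t^{1/q}\Psi(y)$. With (4.7), this gives $\mathcal J(y)\ge\Psi(y)/K-KZ$. Thus $\mathcal J\ge-KZ$, and $\mathcal J(y)\le0$ implies $\Psi(y)\le KZ$.

Start at $y=0$, and let $r'=-\mathcal J'(y)$. This is the residual that the update by $y$ would produce. If $\Gamma(r')\le\Gamma(r)/(2K_1)$, stop, since (4.6) gives $\Psi^*(r')\le Z/2$.

Otherwise $\Gamma(r')>Z/(2K_1^2)$, and we replace $y$ by $y+\delta u_{r'}$. By (4.7),

$$\mathcal J(y+\delta u_{r'})\le\mathcal J(y)-\delta\,r'(u_{r'})+K\delta^{1+1/q}\big(\Psi(y)+\Psi(u_{r'})\big)\le\mathcal J(y)-\frac{\delta Z}{4K_1^2}$$

for a sufficiently small inverse polylogarithmic $\delta$. Hence the stage stops within $K$ steps. ∎

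In a quasi-solution, $\sigma$ is a flow with net outflow $s_i$ at node $i$. It runs in the direction of decreasing $Y$, where the ground has value zero. So it decomposes into weighted paths along which $Y$ decreases. Each path starts at the ground or at a node with $s_i>0$, and ends at the ground or at a node with $s_i<0$. We do not continue paths through the ground. The paths with endpoint $i$ have total weight $|s_i|$.

Given $x$, call a path *broken* if $\sum|\nabla_ex|>3$ over its non-grounded edges. Put

$$\mathcal E(y)=\Phi'(y)+\sum_im_i(y_i-b_i)^2 .$$

**Lemma 4.5.** *A quasi-solution has the following properties.*

1. *$-1/N\le Y\le1+1/N$ and $|s_i|\le4m_i$.*
2. *$\mathcal E(Y)\lesssim\mathcal E(y)+|m|/N$ for every $y$. Also, $\mathcal E(Y)\lesssim\big(\sum_is_ib_i\big)_++|m|/N$.*
3. *If all non-grounded edges belong to $G$, the broken paths have total weight $\lesssim\Phi(x)$.*
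4. *For some path decomposition, the total weights $W_{ij}=W_{ji}$ of the paths between $i$ and $j$ form a matrix with $O(N)$ nonzero entries that can be computed efficiently.*

*Proof.* For (1), test (4.5) with $(Y-1-1/N)_+$ and $(-Y-1/N)_+$.

For the first part of (2), test with $Y-y$ and use (3.2). For the second, testing with $Y$ gives

$$\sum_e\sigma_e\nabla_eY+\sum_is_i(b_i'-Y_i)=\sum_is_ib_i'\le\sum_is_ib_i+4|m|/N .$$

For (3), the drops of $Y$ along a path sum to at most $2$. A broken path therefore has $\sum(|\nabla_ex|-|\nabla_eY|)_+>1$ over its non-grounded edges. The broken weight is thus at most

$$\sum_e|\sigma_e|\,(|\nabla_ex|-|\nabla_eY|)_+\le2\sum_eg_e(|\nabla_ex|)\,|\nabla_ex|\lesssim\Phi(x).$$

For (4), represent the flow on each edge, source and sink by an interval of that length. At each node, concatenate the incoming intervals and the outgoing intervals, and identify the two. This is a piecewise translation with $O(\text{degree}+1)$ pieces. Following these maps defines a path decomposition.

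Sort the nodes by decreasing $Y$, and compose the maps over consecutive blocks of $2,4,8,\dots$ nodes. Flow between two adjacent blocks runs in one direction only. Their maps are therefore composed by overlaying two partitions of each connecting edge, which is done by sorting. The number of pieces is at most the sum of the numbers for the two blocks. After $O(\log N)$ rounds we have $W$. ∎

## 5. Weak Poincaré inequalities

Suppose that frames for extensions of $G$ can be computed efficiently. We construct good profiles at a given amplitude $a$. Replacing $g_e(t)$ by $g_e(at)/a$ preserves the bounds on $g_e(t)/t$ and preserves frames. So we take $a=1$ in Lemmas 5.1–5.3.

The constants and the explicit powers of $\log N$ in these lemmas do not depend on the quality of the frames. That quality affects only the running time.

### 5.1. Clusters

Let $\omega$ be a labeling of the nodes. Define $\Phi^\omega$ from $\Phi$ by replacing $\varphi_e(y_i-y_j)$ with $\varphi_e(y_i)+\varphi_e(y_j)$ whenever $\omega(i)\ne\omega(j)$. Since $\Phi^\omega\approx\Phi^\omega+\Phi$, the energy $\Phi^\omega$ with mass terms added is equivalent to that of an extension of $G$. Lemma 4.4 therefore applies both to $\Phi'=\Phi$ and to $\Phi'=\Phi^\omega$.

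**Lemma 5.1.** *Fix a constant $c_0>0$. Given masses $m_i\in[1/Q,Q]$, one can efficiently compute a labeling $\omega$, a set $A$ of nodes, and a profile $\chi$ equal to one on $A$, such that*

$$\Phi^\omega(\chi)+m(A^c)\le c_0|m|.\tag{5.1}$$

*Moreover, for every $x$ there is a function $\bar x$, depending only on the label, with*

$$m\{i\in A:|x_i-\bar x_i|>\lambda_0\}\le\lambda_0\Phi(x),\qquad\lambda_0=C\log^{12}N.\tag{5.2}$$

*Proof.* We maintain a stochastic matrix $\Pi$, with rows $\Pi_i$, stored as a product of sparse matrices. Initially $\Pi$ is the identity. Take $R=\lceil C\log N\rceil$ and put

$$\epsilon=c/R,\qquad\epsilon'=\epsilon/(16R),\qquad\delta=c\,\epsilon'^2/\log N,$$

where $c$ is a small constant. Each round has two parts.

*Choosing targets.* Let $\xi$ have independent standard Cauchy entries. Then

$$\mathbb E\cos\big((\Pi\xi)_i-(\Pi\xi)_j\big)=e^{-\|\Pi_i-\Pi_j\|_1}.$$

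As in [26], concatenate the pairs $(\cos(\Pi\xi)_i,\sin(\Pi\xi)_i)$ over $O(\delta^{-2}\log N)$ samples, and normalize to obtain unit vectors $\psi_i$. By Hoeffding's inequality, with high probability,

$$\big|\psi_i\cdot\psi_j-e^{-\|\Pi_i-\Pi_j\|_1}\big|\le\delta\quad\text{for all }i,j .$$

Draw standard Gaussian vectors $\eta^1,\dots,\eta^R$, and put $b^r_i=\mathbf 1[\eta^r\cdot\psi_i>0]$. Call $i$ *exceptional* if $|\eta^r\cdot\psi_i|\le\epsilon'$ for some $r$. The expected exceptional mass is at most $\epsilon|m|/16$. Redraw until it is at most $\epsilon|m|/8$. With high probability, $O(\log N)$ draws suffice and the following hold.

- **(a)** If $b_i^r=b_j^r$ for all $r$, then $\|\Pi_i-\Pi_j\|_1\le1$. Indeed, otherwise $\psi_i\cdot\psi_j\le1/2$, and each target separates the pair with probability at least $1/3$.
- **(b)** If $i,j$ are not exceptional and $b^r_i\ne b^r_j$ for some $r$, then $\|\Pi_i-\Pi_j\|_1>\delta$. Indeed, otherwise $|\psi_i-\psi_j|^2\le4\delta$, and $|\eta^r\cdot(\psi_i-\psi_j)|\le C\sqrt{\delta\log N}<\epsilon'$.

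*Mixing.* For each target $b^r$, compute a quasi-solution $(Y^r,\sigma^r,s^r)$ with $\Phi'=\Phi$. Stop if $\sum_is^r_ib_i^r<\epsilon|m|$ for every $r$.

Otherwise choose an $r$ for which this fails, and compute $W$ by Lemma 4.5(4). The paths from $\{b^r=1\}$ to $\{b^r=0\}$ have weight at least $\epsilon|m|$. Those with an exceptional endpoint have weight at most $\epsilon|m|/2$. By (b),

$$\sum_{i,j}W_{ij}\|\Pi_i-\Pi_j\|_1^2\ge\epsilon\delta^2|m|/2.\tag{5.3}$$

Let $L$ be the stochastic matrix with off-diagonal entries $W_{ij}/(8m_i)$. It preserves the measure $m$, and $L_{ii}\ge1/2$. Replace $\Pi$ by $\Pi'=L\Pi$.

*Number of rounds.* Let $H$ denote Shannon entropy. Pinsker's inequality gives

$$H(\Pi_i')-\sum_jL_{ij}H(\Pi_j)\ge\frac12\sum_jL_{ij}\|\Pi_j-\Pi'_i\|_1^2\ge\frac1{12}\sum_jL_{ij}\|\Pi_j-\Pi_i\|_1^2 .$$

The second step uses the triangle inequality and $L_{ii}\ge1/2$. By (5.3), the potential $\sum_im_iH(\Pi_i)$ increases by $\gtrsim\epsilon\delta^2|m|$ in each round. It lies in $[0,|m|\log N]$, so we stop after $T\lesssim\log^{12}N$ updates.

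*Proof of (5.1).* At termination, Lemma 4.5(2) gives $\Phi(Y^r)+\sum_im_i(Y^r_i-b^r_i)^2\lesssim\epsilon|m|$ for each $r$. Define

$$\omega(i)=\big(\mathbf 1[Y_i^r>\tfrac12]\big)_{r\le R},\qquad A=\{i:|Y_i^r-b_i^r|\le\tfrac14\text{ for all }r\},\qquad\chi_i=\min\{1,\,4\min_r|Y_i^r-\tfrac12|\}.$$

Then $\chi=1$ on $A$, and $m(A^c)\lesssim R\epsilon|m|$. On every edge, $|\nabla_e\chi|\le4\max_r|\nabla_eY^r|$. If the labels at the ends of $e$ differ, both values of $\chi$ obey the same bound. Thus $\Phi^\omega(\chi)\lesssim R\epsilon|m|$, and (5.1) follows for small $c$.

*Proof of (5.2).* Consider the $T$-step Markov chain whose transition matrices are the factors of $\Pi$, started from the measure $m$. Each step preserves $m$. By Lemma 4.5(3), the mass of the trajectories on which a given step changes $x$ by more than $3$ is $\lesssim\Phi(x)$. Hence

$$\sum_im_i\,\Pi_i\{j:|x_j-x_i|>3T\}\lesssim T\Phi(x).$$

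Call $i$ *typical* if $\Pi_i\{j:|x_j-x_i|>3T\}<1/4$. The other nodes have mass $\lesssim T\Phi(x)$.

Let $i,i'\in A$ be typical and have the same label. They have the same targets, so by (a) the total variation distance between $\Pi_i$ and $\Pi_{i'}$ is at most $1/2$. The sets $\{j:|x_j-x_i|\le3T\}$ and $\{j:|x_j-x_{i'}|\le3T\}$ must therefore meet, and $|x_i-x_{i'}|\le6T$. For each label, let $\bar x$ be the value of $x$ at a typical node of $A$ with that label, or zero if there is none. This proves (5.2). ∎

### 5.2. Cutoff functions and their hierarchy

We next replace $\chi$ by a cutoff function for which a weak Poincaré inequality holds on its whole support, also with respect to its own energy.

Given a profile $X$ and a labeling $\omega$, say that an edge $ij$ is *exposed at $(i,\theta)$* if $X_i>\theta$ and either $X_j\le\theta$ or $\omega(j)\ne\omega(i)$.

**Lemma 5.2.** *Given masses $m_i\in[1/Q,Q]$, one can efficiently compute $\omega$, a profile $X$ and masses $\mu\ge0$ with the following properties, where $\lambda_1\lesssim\log^{12}N$.*

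1. *$|\mu|+m\{X<1\}\le|m|/4$.*
2. *For every $x$ there is $\bar x$, depending only on the label, such that $D=\{i:X_i>0,\ |x_i-\bar x_i|>\lambda_1\}$ satisfies $(m+\mu)(D)\le\lambda_1\Phi(x)$.*
3. *For any list of profiles containing $X$, and every node $i$,*
$$\sum_{e\ni i}\int_0^1c_e(\theta)\,\mathbf 1[e\text{ is exposed at }(i,\theta)]\,d\theta\le\mu_i .$$

*Proof.* Take $\omega,A,\chi$ from Lemma 5.1. Compute a quasi-solution for $\Phi'=\Phi^\omega$ and $b=\mathbf 1_A$. Comparison with $\chi$ in Lemma 4.5(2) gives $\mathcal E(Y)\lesssim(c_0+1/N)|m|$.

Let $X$ be $3Y-1$ truncated to $[0,1]$. If $X_i=0$, put $\mu_i=0$. Otherwise let $\mu_i$ be $C_2$ times the sum of $|\sigma_e\nabla_eY|$ over the edges, grounded or not, that carry flow out of $i$.

Suppose $e=ij$ is exposed at $(i,\theta)$ for some $\theta$. If the labels agree, then $e$ carries flow out of $i$, and its contribution to (3) is at most $|\nabla_eX|\,g_e(|\nabla_eX|)\lesssim|\sigma_e\nabla_eY|$. If they differ, its contribution is at most $g_e(1)\lesssim Y_ig_e(Y_i)$, since $Y_i>1/3$. The corresponding grounded edge accounts for this term. Thus (3) holds for a suitable $C_2=C_2(q)$.

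We have $|\mu|\lesssim\mathcal E(Y)$ and $m\{X<1\}\le m(A^c)+9\mathcal E(Y)$. This proves (1) for small $c_0$.

For (2), take $\bar x$ from (5.2). Call a flow path *bad* if it is broken or starts at a node $j\in A$ with $|x_j-\bar x_j|>\lambda_0$. By Lemma 4.5 and (5.2), the bad paths have weight $\lesssim\lambda_0\Phi(x)$.

A path visiting a node with $X_i>0$ starts at a source with $Y>1/3$. Such a source belongs to $A$, by (4.5). The label is constant along the path. So, if $\lambda_1\ge\lambda_0+3$, every path visiting $D$ is bad.

The drops of $Y$ along a path sum to at most $2$, so $\mu(D)$ is at most $2C_2$ times the bad weight. Each $i\in D\setminus A$ is a sink with $-s_i\ge m_i/8$, so $m(D\setminus A)$ is at most eight times the bad weight. Finally, (5.2) bounds $m(D\cap A)$. ∎

**Lemma 5.3.** *One can efficiently compute profiles that are $\lambda_*$-good at the given amplitude, where $\lambda_*=C\log^{14}N$.*

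*Proof.* Let $m^0_i=P^2$, so that $m_i^0\ge\sum_{e\ni i}g_e(1)$. Given $m^l$, apply Lemma 5.2 to obtain $\omega_l$, $X_l$ and $\mu^l$. Define

$$m^{l+1}=\mu^l+m^l\,\mathbf 1_{\{X_l<1\}}+\text{constant},$$

with the constant chosen so that $|m^{l+1}|=|m^l|/2$. By Lemma 5.2(1), this constant is at least $|m^{l+1}|/(2N)$.

Stop at the first $J$ with $|m^J|\le P^{-3}$. Then $J\lesssim\log N$, and all masses passed to Lemma 5.2 lie in $[1/Q,Q]$. We verify (4.2) for $X_0,\dots,X_{J-1}$.

If $\max x-\min x<1$, a constant $y$ suffices. Otherwise

$$\Phi(x)\ge1/(2PN)\ge|m^J| .$$

Take $\bar x^l$ and $D_l$ from Lemma 5.2(2), and put $r_l=2(J-l)\lambda_1$.

Start with $y^J=0$ and proceed downward in $l$. If $X_l(i)>\theta$, let $y_i^l(\theta)$ be the projection of $y_i^{l+1}(\theta)$ onto $[\bar x^l_i-r_l,\ \bar x^l_i+r_l]$. Otherwise leave the value unchanged. Finally, let $y_i(\theta)$ be the projection of $y^0_i(\theta)$ onto the interval of radius $r_0+\lambda_1$ about $x_i$. This is a step function satisfying the first inequality of (4.2).

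Let $B_J$ be the set of all nodes. For $l<J$, let

$$B_l=\{i:|y_i^l(\theta)-x_i|>r_l+\lambda_1\text{ for some }\theta\}.$$

If $i\notin D_l$ and $X_l(i)>\theta$, the projection at level $l$ leaves an error of at most $r_l+\lambda_1$. Therefore

$$B_l\subset D_l\cup\big(B_{l+1}\cap\{X_l<1\}\big).$$

It follows that $m^l(B_l)\le\lambda_1\Phi(x)+m^{l+1}(B_{l+1})$, and hence

$$m^l(B_l)\le(J\lambda_1+1)\Phi(x)\qquad(0\le l\le J).\tag{5.4}$$

Suppose that $y(\theta)$ differs at the two ends of an edge. Consider the first step of the construction at which the two values differ.

If it is the final projection, one end lies in $B_0$.

If it is the projection at level $l$, the two ends did not undergo the same operation. So the edge is exposed at $(i,\theta)$ for an end $i$ whose value changed. This end lies in $D_l\cup B_{l+1}$, because otherwise $|y_i^{l+1}(\theta)-\bar x_i^l|\le r_{l+1}+2\lambda_1=r_l$.

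By Lemma 5.2, the inequality $\mu^l\le m^{l+1}$, and (5.4),

$$\sum_e\int_0^1c_e(\theta)\,\mathbf 1[\nabla_ey(\theta)\ne0]\,d\theta\le m^0(B_0)+\sum_{l<J}\mu^l(D_l\cup B_{l+1})\lesssim J^2\lambda_1\Phi(x).\qquad∎$$

### 5.3. Proof of Proposition 3.2

Let $G_s$ be $G$ together with an edge from $o$ to every other node, with law $2^{-s}P^2t$. Let $s$ run from $0$ until this slope is at most $P^{-4}$. There are $O(\log N)$ such networks. We apply Sections 4, 5.1 and 5.2 to them, with $2N$ and $P^5$ in place of $N$ and $P$.

For $G_0$, the empty list of profiles is $4$-good at every amplitude. To see this, set $y_i=x_i$ if $|x_i-x_o|>a$, and $y_i=x_o$ otherwise. Every edge on which $y$ jumps has an end $i$ with $|x_i-x_o|>a$. At such a node, $a\sum_{e\ni i}g_e(a)\le2P^2a^2$. This is at most four times the energy of the added edge $oi$.

Suppose that we have $\lambda_*$-good profiles for $G_s$ at all $a\in\mathcal A$. Passing to $G_{s+1}$ does not increase any $c_e$, and decreases the energy by at most a factor of two. So the same profiles are $2\lambda_*$-good for $G_{s+1}$. Lemma 4.3 supplies frames for the extensions of $G_{s+1}$. Lemma 5.3 then supplies new profiles for $G_{s+1}$, at all $a\in\mathcal A$, that are again $\lambda_*$-good.

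In the last network, the added edges have energy at most

$$\tfrac12NP^{-4}(\max x-\min x)^2\le\Phi(x).$$

Its profiles are therefore $2\lambda_*$-good for $G$. Apply Lemma 4.3 to $\Phi(x)+x_o^2/2$, and replace each $\chi_k$ by $\chi_k-\chi_k(o)$. This gives the required frame.

The construction makes polylogarithmically many calls to efficient subroutines, and the bound $2\lambda_*$ is the same in every call. A union bound over their failure probabilities shows that the whole construction is efficient. ∎

## 6. Conclusion

With subspaces adapted to the iterate, the additive Schwarz method for the $p$-Laplacian converges linearly for all data. Its convergence constant $\gamma$, its work per element in each iteration, and its parallel time per iteration are polylogarithmic in the number of elements. No regularity or nondegeneracy of the solution is needed.

These are complexity results in exact arithmetic. The powers of the logarithm are large and grow as $p\to1$ or $p\to\infty$, and we have not implemented the construction. The theorems make no claim about the fixed geometric coarse space of [14]. It remains open whether the logarithms in Theorem 2.1 can be removed, and whether a simpler construction gives comparable decompositions in practice.
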